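# Network Flow Interdiction is NP-Hard to Approximate within $n^{1-\varepsilon}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of deleting vertices or edges from a network, within a budget, so as to minimize the maximum flow from a source to a sink. We prove that for every $\varepsilon>0$ it is NP-hard to approximate within $n^{1-\varepsilon}$, even in sparse undirected graphs with unit deletion costs. The known $O(n)$-approximations are therefore essentially optimal unless P = NP. With general costs, the same bound holds if the flow must be optimal and the budget may be exceeded. The result extends to vertex downgrading, $k$-route $st$-cuts, budgeted minimum cuts and minimum-size bounded-capacity cuts. All these bounds follow from a deterministic reduction showing that the smallest set violating Hall's condition in a bipartite graph is NP-hard to approximate within $n^{1-\varepsilon}$.

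## 1 Introduction

An interdiction problem asks how much damage an attacker with limited resources can do to a network. The classical example is the interdiction of a maximum $st$-flow, or equivalently of a minimum $st$-cut. It has been known to be strongly NP-hard since 1993 [18, 20], but its approximability has remained open.

Let $G$ be a graph with $n$ vertices, a source $s$, a sink $t$ and integer edge capacities, and let $b$ be a budget.

**Problem 1. Weighted Network Vertex Interdiction Problem (WNVIP) and its special cases.** Each vertex other than $s,t$ has an interdiction cost. Delete vertices of total cost at most $b$ so as to minimize the maximum $st$-flow. As in [1], the case of unit interdiction costs is called **NVIP**. If the capacities are also unit, it is called **NVIP with unit costs**.

**Problem 2. Network Flow Interdiction (NFI).** Each edge has an interdiction cost. Delete edges of total cost at most $b$ so as to minimize the maximum $st$-flow.

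We use the following known reductions.

1. NFI reduces to WNVIP by subdividing edges. Undirected instances reduce to directed ones by replacing each edge with two opposite arcs.
2. In the Network Vertex Downgrading Problem (**NVDP**) of Aissi, Chen and Ravi [1], the capacity of an arc depends on which of its ends are attacked. WNVIP is the case in which attacking either end makes the capacity zero.
3. The **$k$-route $st$-cut** problem asks for a minimum-weight set of edges whose removal leaves fewer than $k$ edge-disjoint, or vertex-disjoint, $st$-paths. For nonadjacent $s,t$, these are NFI with unit interdiction costs and NVIP, respectively, with $b=k-1$ [9, 11].

Our lower bounds pass through a problem on bipartite graphs. We write $\Gamma(X)$ for the neighborhood of a vertex set $X$.

**Problem 3. Minimum Hall Violator Problem (MHVP).** Given a bipartite graph $B=(L,R,E)$, find a smallest *violator*, that is, a set $X\subseteq L$ with $|\Gamma(X)|<|X|$. We denote its size by $\operatorname{hall}(B)$, which is $\infty$ if there is no violator. We also write $|B|=|L|+|R|+|E|$.

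### Related Works.

**Definition 1.** An **$(\alpha,\beta)$-approximation** is a polynomial time algorithm that spends at most $\beta b$ and leaves a flow of at most $\alpha$ times the optimum for budget $b$.

Chestnut and Zenklusen [7] give a $(2(n-1),1)$-approximation for undirected NFI. Chuzhoy et al. [9] give a $(k+1)$-approximation for both versions of $k$-route $st$-cut, and hence an $(O(n),1)$-approximation for undirected NVIP. Relaxing both criteria helps greatly. Burch et al. [6] obtain a $(1+1/\eta,1+\eta)$-approximation for NFI for every $\eta>0$, and Aissi et al. [1] obtain a $(4,4)$-approximation for NVDP.

The main evidence against unicriterion approximations has come from the Densest $k$-Subgraph problem (DkS) and its hypergraph versions [1, 7, 9, 11]. With Manurangsi's theorem [16], these reductions exclude a factor $n^{1/(\log\log n)^{c}}$, for some constant $c$, under the Exponential Time Hypothesis. Some polynomial factors are excluded under average-case conjectures [8, 9]. For NP-hardness, recent work on DkS gives a small constant factor; see [19]. This route cannot reach a near-linear factor, since DkS itself has an $O(n^{1/4+\varepsilon})$-approximation.

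MHVP is the problem of computing the girth of a transversal matroid, and its exact version is known to be NP-hard (see [2]). Bipartite vertex expansion was first used as a proxy for interdiction in [9].

Our proof assumes only the PCP theorem, in the form given by Feige [10]. Its algebraic tool is the lossless expansion of multiplicity codes, due to Kalev and Ta-Shma [14], who build on Guruswami, Umans and Vadhan [12]. We also borrow ideas from proof systems: low-degree encodings along axis-parallel lines [4], eliminating one variable at a time [15], recursive composition [3], and comparing three families of planes [5].

### Our Contributions.

1. We show that MHVP is NP-hard to approximate within $|B|^{1-\varepsilon}$. (Section 2, Appendices A–C)
2. We deduce that, unless P = NP, none of NFI, WNVIP and NVDP has an $(n^{1-\varepsilon},1)$- or a $(1,n^{1-\varepsilon})$-approximation. The first bound holds with unit interdiction costs, so the algorithms of [7] and [9] are optimal up to a factor $n^{\varepsilon}$. (Section 3)
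3. We show that the tradeoff of Burch et al. has the right exponents. For constants $a,c\in(0,1)$, an $(n^{a},1+n^{-c})$-approximation for NFI exists if $a>c$ and is NP-hard to obtain if $a<c$. (Section 3)
4. We obtain near-linear NP-hardness for $k$-route $st$-cut, budgeted minimum $st$-cut [17] and minimum-size bounded-capacity cut [13]. (Section 3)

## 2 Minimum Hall Violator Problem (MHVP)

This section gives the construction behind the following theorem. The lemmas are proved in the appendices.

**Theorem 1.** *For every fixed $\varepsilon\in(0,1/2)$, it is NP-hard to distinguish bipartite graphs with $\operatorname{hall}(B)\le |B|^{\varepsilon}$ from those with $\operatorname{hall}(B)>|B|^{1-\varepsilon}$.*

Think of each chosen left vertex as earning one unit, and of each neighbor as costing one unit. Such a model can express that a choice forces *all* of its consequences. To encode a formula we must also express that a label has *some* valid extension. We can charge for the label and refund the charge for an extension, but then two extensions of one label earn the refund twice.

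To prevent this, we let each extension serve many places at once, chosen so that distinct extensions rarely serve the same label. Double refunds are then negligible unless a very large number of labels is chosen. This gives a gap, but the labels are too long to enumerate. A recursive step shortens them until the number of labels is barely larger than the size of the sets we can control.

**Parameters.** We reduce from the following problem [10]. There is a constant $\gamma>0$ for which it is NP-hard to distinguish satisfiable 3CNF formulas from *far* ones, in which every assignment falsifies at least a $\gamma$ fraction of the clauses. This holds when every clause has three distinct variables and every variable occurs in exactly five clauses. We may assume that $1/\gamma$ is an integer.

Let $\Phi$ be such a formula, with $N$ variables and $M=5N/3$ clauses. Fix an integer $\kappa\ge 5/\varepsilon$ and assume that $N$ is large in terms of $\kappa$ and $\gamma$. Put $d=\lceil\log_2N\rceil$, let $D$ be the least integer with $d^D\ge N$, and choose a prime $p\in[d^{100\kappa},2d^{100\kappa}]$. Set
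$$\mu=\kappa D,\qquad K=p^{(\kappa-2)D},\qquad \delta=d^{-90}.$$
Then $D\ge2$, $\mu=o(d)$ and $N^{100}\le p^D\le N^{O(\kappa)}$.

Let $\mathbb F=\mathbb F_p$. Let $P_\ell\cong\mathbb F^\ell$ be the space of polynomials in $\mathbb F[T]$ of degree less than $\ell$. Expectations over indices are uniform.

**Hashing Small Sets.** Put $H=P_\mu$. For $c\in\mathbb F$ and $y\in\mathbb F^\Delta\cong P_\Delta$, define
$$\theta_c=(T-c)^\mu,\qquad A_cy=(T^\mu y\bmod\theta_c)\in H .$$
We call the linear map $(h,y)\mapsto h+A_cy$ *absorbing $y$ at $c$*.

**Lemma 1.**

*(a) Let $\mu+\Delta\le d^5$ and $X\subseteq H\times\mathbb F^\Delta$ with $|X|\le 8K$. Then*
$$\mathbb E_c\,|\{h+A_cy:(h,y)\in X\}|\ge(1-\delta)|X|.$$
*The same holds if the members of $X$ have further coordinates that the map leaves unchanged.*

*(b) Let $X$ be a set of at most $K$ quadruples of polynomials in a variable $Z$, of degree less than $d$ and with coefficients in $P_{d^5}$. Then*
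$$\mathbb E_c\,|\{g(\theta_c):g\in X\}|\ge(1-4d\delta)|X|.$$

**A Succinct Model for MHVP.** A *system* has two kinds of nodes, *items* and *ports*. Every node has a positive integer weight $w$ and a space of *labels*, which is a vector space over $\mathbb F$. A *link* $e$ goes from an item to a port and carries an affine map $\varphi_e$ between their label spaces. Parallel links are allowed, and every port has between one and eight links. We write $\Omega$ for the total weight of all nodes.

A *selection* $X$ gives each item $u$ a set $X_u$ of its labels. Port $v$ then *receives* the set $\Gamma_v(X)=\bigcup_{e=(u,v)}\varphi_e(X_u)$. Define
$$\operatorname{gain}(X)=\sum_u w_u|X_u|,\qquad \operatorname{loss}(X)=\sum_v w_v|\Gamma_v(X)|,$$
and let $\sigma(X)=\operatorname{gain}(X)-\operatorname{loss}(X)$. A selection is *small* if $|X_u|\le K$ for all $u$.

A system is **$\eta$-complete** if some selection with exactly one label per item has $\sigma\ge\eta\cdot\operatorname{gain}$. It is **$\xi$-sound** if every small selection has $\sigma\le\xi\cdot\operatorname{gain}$. Neither property changes when all weights are scaled, so we analyze each construction before clearing denominators.

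**Constructing the System $\mathcal S_0$.** Identify the variables with distinct tuples $i\in\{0,\dots,d-1\}^D$. An assignment $(x_i)$ will be represented by the polynomial $f=\sum_i x_iZ_1^{i_1}\cdots Z_D^{i_D}$. Each clause extracts its three coefficients from $f$ in $D$ steps.

Let $V=P_{2\mu dD}$. In the table, $a$ ranges over $\mathbb F^D$, $C$ over the clauses, $i$ over the variables, and $\Lambda$ over the lines of $\mathbb F^D$ parallel to the $\ell$-th axis. Each total weight is divided equally among the corresponding nodes.

| Nodes | Labels | Total weight |
|---|---|---|
| root items $a$ | $V$ | $31+\gamma$ |
| line items $(C,\ell,\Lambda)$, $1\le\ell\le D$ | quadruples $g=(g_0,g_1,g_2,g_3)$ | $4$ for each $\ell$ |
| clause ports $(C,\ell,a)$, $1\le\ell\le D+1$ | $V^4$ | $4$ for each $\ell$ |
| variable ports $(i,a)$ | $V^2$ | $3$ |

Each $g_k$ is a polynomial in $Z$ of degree less than $d$ with coefficients in $P_{\mu dD}$. Thus all label spaces have dimension at most $4d^4$. Multiplying by $Mp^D/\gamma$ makes the weights integral, with $\Omega=O(MDp^D)$.

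Let $C$ have variables $i^1,i^2,i^3$. For a label $g$ of $(C,\ell,\Lambda)$ and a point $a\in\Lambda$, define
$$\operatorname{in}_a(g)=g(\theta_{a_\ell}),\qquad
\operatorname{out}_a(g)=\big(g_0(\theta_{a_\ell}),\,[Z^{i^1_\ell}]g_1,\,[Z^{i^2_\ell}]g_2,\,[Z^{i^3_\ell}]g_3\big),$$
where $[Z^j]$ takes the coefficient of $Z^j$. For every clause $C$ we add the following links.

1. Root $a$ sends $z\mapsto(z,z,z,z)$ to $(C,1,a)$.
2. For each $a\in\Lambda$, item $(C,\ell,\Lambda)$ sends $\operatorname{in}_a$ to $(C,\ell,a)$ and $\operatorname{out}_a$ to $(C,\ell+1,a)$.
3. For each of the seven assignments $\omega\in\{0,1\}^3$ satisfying $C$, root $a$ sends $z\mapsto(z,\omega)$ to $(C,D+1,a)$.
4. For each $a\in\Lambda$ and $k\in\{1,2,3\}$, item $(C,D,\Lambda)$ sends entries $0$ and $k$ of $\operatorname{out}_a$ to $(i^k,a)$.

Every port has two, five or eight links.

**Lemma 2.** *If $\Phi$ is satisfiable, then $\mathcal S_0$ is $d^{-1}$-complete. If $\Phi$ is far, then $\mathcal S_0$ is $4d\delta$-sound.*

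The idea is to follow a root label $z$ through the ports of each clause. By Lemma 1(b), the line items can pay only for labels that they continue. So either the continuation of $z$ stops and is charged, or it reaches values for the three variables. If $\Phi$ is far, many of these values falsify their clause or disagree with each other, and both events are charged.

**Constructing the System $\mathcal S_1$.** Call a system *normal* if

- every port has label space $H$;
- every item $u$ has label space $H\times\mathbb F^{\Delta_u}$, where the *width* $\Delta_u$ is at most $4d^4$;
- every link has the form $(h,y)\mapsto h+(\text{an affine function of }y)$.

To make $\mathcal S_0$ normal, add a coordinate $h\in H$ to every item label and multiply the item weights by $p$. Replace each port $v$ by $p$ ports $(v,c)$, $c\in\mathbb F$, each of weight $w_v$. Replace each link $e$ into $v$ by the links $(h,y)\mapsto h+A_c\varphi_e(y)$ into $(v,c)$. The resulting system $\mathcal S_1$ has $p$ times the total weight of $\mathcal S_0$.

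**Lemma 3.** *If $\Phi$ is satisfiable, then $\mathcal S_1$ is $d^{-1}$-complete. If $\Phi$ is far, then $\mathcal S_1$ is $5d\delta$-sound.*

**Splitting the Items.** Let $u$ be an item of width $\Delta\ge3$ in a normal system. Write its labels as $x=(h,y_1,y_2,y_3)$, with blocks of length $\lfloor\Delta/3\rfloor$ or $\lceil\Delta/3\rceil$. For each link $e$ out of $u$, write
$$\varphi_e(x)=h+\varphi'_e(y_1,y_2)+\varphi''_e(y_3)$$
with $\varphi'_e,\varphi''_e$ affine, and let $w_e$ be the weight of the port of $e$. Put $\lambda_u=w_u+\sum_e w_e$, and define
$$\pi_{j,c}(x)=\big(h+A_cy_j,\ (y_k)_{k\ne j}\big),\qquad \psi_e(x)=\big(h+\varphi_e'(y_1,y_2),\ y_3\big).$$
We replace $u$ and its links by the following nodes. The middle column gives the label that represents $x$, and thereby the label space.

| Node | Label representing $x$ | Weight |
|---|---|---|
| plane item $(j,c)$, $j\in\{1,2,3\}$, $c\in\mathbb F$ | $\pi_{j,c}(x)$ | $\lambda_u/p$, plus $w_u/p$ if $j=1$ |
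| relay item $e$ | $\psi_e(x)$ | $w_e$ |
| grid port $(c_1,c_2,c_3)\in\mathbb F^3$ | $h+\sum_jA_{c_j}y_j$ | $3\lambda_u/p^3$ |
| relay port $(e,c)$, $c\in\mathbb F$ | $h+\varphi'_e(y_1,y_2)+A_cy_3$ | $w_e/p$ |

The new links are as follows.

1. Plane $(j,c_j)$ is linked to grid port $(c_1,c_2,c_3)$ by absorbing $y_k$ at $c_k$ for both $k\ne j$.
2. Plane $(3,c)$ sends $(h',y_1,y_2)\mapsto h'+\varphi'_e(y_1,y_2)$ to $(e,c)$.
3. Relay $e$ sends $(h',y_3)\mapsto h'+A_cy_3$ to each $(e,c)$. It also sends $(h',y_3)\mapsto h'+\varphi''_e(y_3)$ to the original port of $e$.

A *round* splits all items of width at least 3 and then multiplies all weights by $p^3$. The result is again normal. The items replacing $u$ have width at most $\lceil2\Delta/3\rceil\le4\Delta/5$.

**Lemma 4.** *A round multiplies $\Omega$ by at most $65p^3$. For $\eta,\xi>0$, it turns an $\eta$-complete system into an $\eta/36$-complete one, and a $\xi$-sound system into a $(\xi+7\delta)$-sound one.*

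For soundness, we show that the grid ports charge for plane labels that do not fit together into labels of $u$. The relay ports then charge for images of these labels that fail to reach the original ports.

**Constructing the Graph $B$.**

*Proof of Theorem 1.* Apply $J=\lceil16\log_2d\rceil$ rounds to $\mathcal S_1$. Since $4d^4(4/5)^J<1$, all widths are now at most 2. If $\Phi$ is satisfiable, the final system is $d^{-84}$-complete, because $36^J\le d^{83}$ for large $d$. If $\Phi$ is far, it is $d^{-88}$-sound, because $5d+7J\le d^2$.

Let $q=d^{85}$. The total weight of the final system satisfies
$$q\Omega\le q\cdot O(MDp^{D+1})\cdot(65p^3)^J=p^DN^{1+o(1)}\le p^{2D}.$$

For each item $u$ and each of its labels $x$, put $(q-1)w_u$ copies of $(u,x)$ in $L$. For each port $v$ and each $z\in H$, put $qw_v$ copies of $(v,z)$ in $R$. For each link $e=(u,v)$, join all copies of $(u,x)$ to all copies of $(v,\varphi_e(x))$.

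There are at most $q\Omega p^{\mu+2}$ vertices, and each left vertex has degree at most $8q\Omega$. Hence
$$p^{\kappa D}\le|B|\le9(q\Omega)^2p^{\mu+2}\le p^{(\kappa+3)D}.$$
The construction is deterministic and takes time $N^{O(\kappa^2)}$.

Suppose $\Phi$ is satisfiable. Take all copies of the labels in a selection witnessing completeness. This set has size $(q-1)\operatorname{gain}\le q\Omega$, and its neighborhood has size
$$q\cdot\operatorname{loss}\le q(1-d^{-84})\operatorname{gain}<(q-1)\operatorname{gain}.$$
Thus $\operatorname{hall}(B)\le p^{2D}\le|B|^{2/\kappa}\le|B|^\varepsilon$.

Suppose $\Phi$ is far, and let $U\subseteq L$ have at most $K$ vertices. The labels with a copy in $U$ form a small selection $X$, so
$$|\Gamma(U)|=q\cdot\operatorname{loss}(X)\ge q(1-d^{-88})\operatorname{gain}(X)\ge(q-1)\operatorname{gain}(X)\ge|U|.$$
Thus $\operatorname{hall}(B)>K\ge|B|^{(\kappa-2)/(\kappa+3)}\ge|B|^{1-\varepsilon}$. ∎

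## 3 Hardness Results

**Theorem 2.** *Unless P = NP, the approximations in the following table do not exist for any $\varepsilon>0$. For the interdiction problems, this holds on simple undirected graphs with $O(n)$ edges and polynomially bounded costs and capacities.*

| Problem | $(\alpha,1)$-approximation | $(1,\beta)$-approximation |
|---|---|---|
| NFI, WNVIP, NVDP | $\alpha=n^{1-\varepsilon}$ | $\beta=n^{1-\varepsilon}$ |
| NVIP; NFI with unit interdiction costs | $\alpha=n^{1-\varepsilon}$ | not addressed |
| NVIP with unit costs | $\alpha=n^{1/2-\varepsilon}$ | not addressed |

*Proof.* We may assume $\varepsilon<1/2$. Take $B=(L,R,E)$ from Theorem 1 with parameter $\varepsilon/3$. The two cases then differ by a factor of $|B|^{1-2\varepsilon/3}$.

*Vertex interdiction.* Add $s$ and $t$ to $B$, joining $s$ to all of $L$ and $t$ to all of $R$. Give these edges and the edges of $B$ capacity $|B|$, and call them *heavy*. Also join each $x\in L$ to $t$ by an edge of capacity 1. Use unit interdiction costs and budget $|L|-1$.

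If $X$ is a violator, deleting $(L\setminus X)\cup\Gamma(X)$ respects the budget and leaves a flow of $|X|$. Conversely, take any feasible deletion and let $X$ be the surviving part of $L$. If a vertex of $\Gamma(X)$ survives, so does a heavy $st$-path. Otherwise $|L|-|X|+|\Gamma(X)|\le|L|-1$, so $X$ is a violator and the flow is at least $|X|$. Therefore
$$\min\{\operatorname{hall}(B),|B|\}\le \mathrm{OPT}\le\operatorname{hall}(B).\tag{1}$$

For unit capacities, replace each heavy edge by $2|B|$ internally disjoint paths of length two. At least $|B|$ of their middle vertices survive any feasible deletion, so (1) still holds. This graph has size $O(|B|^2)$, which gives the last row.

*Edge interdiction.* Build a multigraph on $L\cup R\cup\{s,t\}$. Its *red* edges are $sx$ for each $x\in L$, $vt$ for each $v\in R$, and three edges $sv,vx,xt$ for each $xv\in E$. Its *blue* edges are $xt$ for each $x\in L$. Put $b_0=|L|+|E|-1$.

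Consider the cut with source side $\{s\}\cup X\cup Y$, where $X\subseteq L$ and $Y\subseteq R$. It has $|X|$ blue edges. The path $s,v,x,t$ crosses it three times if $x\in X$ and $v\notin Y$, and once otherwise. So its number of red edges is
$$|L|-|X|+|Y|+|E|+2|E(X,R\setminus Y)|\ \ge\ b_0+1-|X|+|\Gamma(X)|,\tag{2}$$
with equality when $Y=\Gamma(X)$. Thus $X$ extends to a cut with at most $b_0$ red edges exactly when $X$ is a violator.

For $(\alpha,1)$-approximation, give red edges capacity $|B|$ and blue edges capacity 1. Use unit interdiction costs and budget $b_0$. A violator $X$ gives a solution of value at most $|X|$. Conversely, suppose a feasible deletion leaves a cut of capacity less than $|B|$. All red edges of that cut were deleted, so its set $X$ is a violator. By (2), at least $|\Gamma(X)|+1$ edges of the cut remain. Any $|\Gamma(X)|+1$ vertices of $X$ form a violator, so (1) holds again.

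For $(1,\beta)$-approximation, give red edges capacity 1 and cost $|B|$, and give blue edges capacity $|B|$ and cost 1. Use budget $\lfloor|B|^{\varepsilon/3}\rfloor$. In the first case of Theorem 1, the optimal flow is at most $b_0$. On the other hand, a deletion of cost less than $|B|$ contains no red edge. If it reduces the flow to at most $b_0$, it contains all blue edges of a cut with at most $b_0$ red edges, and so costs at least $\operatorname{hall}(B)$. In the second case of Theorem 1, reaching flow $b_0$ therefore costs more than $|B|^{1-\varepsilon/3}$.

Replacing each edge by a path of two edges with the same data makes these instances simple. For WNVIP, give each middle vertex the cost of its edge and each other nonterminal vertex cost $|B|$. All instances for the first two rows have size $O(|B|)$, and we may add isolated vertices so that $n=\Theta(|B|)$. The gap then exceeds $n^{1-\varepsilon}$ for large $|B|$. Finally, NVDP contains WNVIP. ∎

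**Corollary 1.** *Let $0<a<c\le1$. Unless P = NP, none of NFI, WNVIP and NVDP has an $(n^a,1+n^{-c})$- or a $(1+n^{-c},n^a)$-approximation.*

*Proof.* Take the instances above with $\varepsilon<1-a/c$. Add isolated vertices so that $n\ge|B|^{1/c}$ and $n=O(|B|^{1/c})$. The quantity that had to be respected exactly, either the budget or the flow bound $b_0$, is an integer smaller than $|B|$. By integrality, a factor $1+n^{-c}$ gives no slack in it. The other factor is $n^a=O(|B|^{a/c})$, which is smaller than the gap. ∎

For $a>c$ and large $n$, the algorithm of [6] with $\eta=n^{-c}$ is an $(n^a,1+n^{-c})$-approximation for NFI. So the threshold $a=c$ is exact.

The *budgeted minimum $st$-cut* problem minimizes the capacity of an $st$-cut subject to a bound on its cost. The *minimum-size bounded-capacity cut* problem minimizes the number of vertices on the source side subject to a bound on the capacity.

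**Corollary 2.** *For every $\varepsilon>0$, both problems are NP-hard to approximate within $n^{1-\varepsilon}$. Both versions of $k$-route $st$-cut are NP-hard to approximate within $k^{1-\varepsilon}$ when $k$ is part of the input.*

*Proof.* For the first problem, let the cost count red edges and the capacity count blue edges, with bound $b_0$. By (2), the optimum is $\operatorname{hall}(B)$. For the second, keep only the red edges, with unit capacities and bound $b_0$. The optimum lies between $\operatorname{hall}(B)$ and $2\operatorname{hall}(B)$. For $k$-route cuts, use the two instances of size $O(|B|)$ that satisfy (1); both have $k=b+1\le|B|$. ∎

## A Validity of the Hash Functions

The following is the theorem of Kalev and Ta-Shma [14] in the form we need. The proof follows their method.

**Lemma 5.** *Every $S\subseteq P_{d^5}$ with $|S|\le8K$ has a linear order in which each member is congruent modulo $\theta_c$ to some later member for at most $\delta p$ values of $c$.*

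*Proof.* By induction, it suffices to find a suitable first member of a nonempty $S$. Write $\mathbf j(f)=(f,f',\dots,f^{(\mu-1)})$ and
$$W=\{(c,\mathbf j(f)(c)):c\in\mathbb F,\ f\in S\}\subseteq\mathbb F^{\mu+1}.$$
Let $r=\lfloor p/d^{96}\rfloor\ge p^{1-1/\kappa}$. Then $r^{\mu+1}\ge p^{(\kappa-1)D}>8pK\ge|W|$. So some nonzero polynomial with all individual degrees less than $r$ vanishes on $W$. Let $Q(T,Y_0,\dots,Y_{\mu-1})$ have least total degree among all nonzero polynomials vanishing on $W$. Its degree is less than $(\mu+1)r\le dr$.

For each $g\in S$, the polynomial $Q(T,\mathbf j(g))$ has degree less than $d^6r\le\delta p$ and vanishes on $\mathbb F$. It is therefore zero. In particular, $Q$ involves some $Y_j$; take the largest such $j$.

Since $\deg Q<p$, the derivative $\partial Q/\partial Y_j$ is nonzero. By the minimality of $Q$, it does not vanish on all of $W$. Hence there is an $f\in S$ for which
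$$Q_f(T)=\frac{\partial Q}{\partial Y_j}(T,\mathbf j(f))$$
is nonzero. This polynomial has at most $\delta p$ roots.

Suppose $Q_f(c)\ne0$ and some $g\in S\setminus\{f\}$ is congruent to $f$ modulo $\theta_c$. Let $k$ be the order of vanishing of $g-f$ at $c$, so $\mu\le k<d^5<p$. For $i\le j$, the derivative $(g-f)^{(i)}$ vanishes at $c$ to order exactly $k-i\ge1$. Expanding $Q$ around $\mathbf j(f)$ gives
$$0=Q(T,\mathbf j(g))-Q(T,\mathbf j(f))\equiv Q_f\cdot(g-f)^{(j)}\pmod{(T-c)^{k-j+1}}.$$
Indeed, the other linear terms have order at least $k-j+1$, and the nonlinear terms have order at least $2(k-j)$. But $Q_f\cdot(g-f)^{(j)}$ has order exactly $k-j$, a contradiction. So $f$ can be placed first. ∎

*Proof of Lemma 1.* For a map on a linearly ordered finite set, the size of the image equals the number of members that collide with no later member.

For (a), apply Lemma 5 to the polynomials $h+T^\mu y$, whose residues modulo $\theta_c$ are $h+A_cy$. If there are further coordinates, apply this separately for each of their values.

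For (b), write each $g\in X$ as the sequence of its $4d$ coefficients, one polynomial after another, with lower powers of $Z$ first. For each prefix, use Lemma 5 to order the coefficients that follow this prefix in members of $X$. These orders define a lexicographic order on $X$.

Suppose $g(\theta_c)=\tilde g(\theta_c)$ for some later $\tilde g$, and let their first difference be the coefficient of $Z^j$ in entry $k$. Dividing $(g_k-\tilde g_k)(\theta_c)=0$ by $\theta_c^{\,j}$ shows that these two coefficients are congruent modulo $\theta_c$. For fixed $g$, each of its $4d$ positions therefore accounts for at most $\delta p$ values of $c$. ∎

## B Validity of the Systems $\mathcal S_0$ and $\mathcal S_1$

*Proof of Lemma 2.*

**Completeness.** Let $(x_i)$ satisfy $\Phi$, and put $f=\sum_ix_iZ_1^{i_1}\cdots Z_D^{i_D}$. Let $f_{i,\ell}\in\mathbb F[Z_{\ell+1},\dots,Z_D]$ be the coefficient of $Z_1^{i_1}\cdots Z_\ell^{i_\ell}$ in $f$. Thus $f_{i,0}=f$ and $f_{i,D}=x_i$. For a clause $C$, put
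$$F_{C,\ell}=(f,\ f_{i^1,\ell-1},\ f_{i^2,\ell-1},\ f_{i^3,\ell-1}).$$
Write $\Theta_a=(\theta_{a_1},\dots,\theta_{a_D})$.

Give root $a$ the label $f(\Theta_a)$. Give $(C,\ell,\Lambda)$ the label obtained from $F_{C,\ell}$ by setting $Z_\ell=Z$ and $Z_j=\theta_{a_j}$ for $j\ne\ell$, where $a$ is any point of $\Lambda$. Its coefficients have degree less than $\mu dD$, as required. Its images under $\operatorname{in}_a$ and $\operatorname{out}_a$ are $F_{C,\ell}(\Theta_a)$ and $F_{C,\ell+1}(\Theta_a)$.

So each port $(C,\ell,a)$ with $\ell\le D$ receives one label. Each port $(C,D+1,a)$ receives seven, since $C$ is satisfied. Each port $(i,a)$ receives only $(f(\Theta_a),x_i)$. The gain is $31+\gamma+4D$ and the loss is $4D+28+3$. Since $D=o(d)$, we get $\sigma=\gamma\ge d^{-1}\operatorname{gain}$.

**Soundness.** Let $\Phi$ be far and let $X$ be a small selection. For $\ell\le D$, call a label received by $(C,\ell,a)$ *stray* if it is not in $\operatorname{in}_a(X_{C,\ell,\Lambda})$, where $\Lambda$ is the line through $a$ in direction $\ell$. Call a label received by $(C,D+1,a)$ *stray* if root $a$ does not send it there. Let $\operatorname{str}(C,a)$ be the total number of stray labels at these $D+1$ ports.

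Let $\operatorname{gain}_{\rm line}$ be the part of the gain due to line items. Applying Lemma 1(b) to each line item gives
$$\operatorname{loss}(X)\ge(1-4d\delta)\operatorname{gain}_{\rm line}
+\mathbb E_a\Big[28|X_a|+4\,\mathbb E_C\operatorname{str}(C,a)+3\,\mathbb E_i|\Gamma_{i,a}(X)|\Big].$$
The roots gain $(31+\gamma)\mathbb E_a|X_a|$. So it suffices to prove, for every $a$, that
$$4\,\mathbb E_C\operatorname{str}(C,a)+3\,\mathbb E_i|\Gamma_{i,a}(X)|\ge(3+\gamma)|X_a|.\tag{3}$$

Fix $z\in X_a$. We count only labels that begin with $z$. Call $C$ *broken* if one of the ports $(C,\ell,a)$ has such a label that is stray. Let $\zeta$ be the fraction of broken clauses, and put $V_i=\{\omega:(z,\omega)\in\Gamma_{i,a}(X)\}$.

Suppose $C$ is not broken. The label $(z,z,z,z)$ at $(C,1,a)$ equals $\operatorname{in}_a(g)$ for some selected $g$. Then $\operatorname{out}_a(g)$ is a label at $(C,2,a)$ that begins with $z$. Repeating this, we find a selected label at level $D$ whose image under $\operatorname{out}_a$ is $(z,\omega_1,\omega_2,\omega_3)$. This image is not stray, so $(\omega_1,\omega_2,\omega_3)$ satisfies $C$. Moreover, $\omega_k\in V_{i^k}$ for each $k$.

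Let $\zeta_0$ and $\zeta_2$ be the fractions of variables with $V_i=\emptyset$ and with $|V_i|\ge2$. A variable with $V_i=\emptyset$ occurs only in broken clauses. Hence $5\zeta_0N\le3\zeta M$, that is, $\zeta_0\le\zeta$.

Set $x_i=1$ if $V_i=\{1\}$ and $x_i=0$ otherwise. This assignment satisfies every unbroken clause whose three sets $V_i$ are singletons. At most a $3\zeta_2$ fraction of the clauses contain a variable with $|V_i|\ge2$. Since $\Phi$ is far, $\zeta+3\zeta_2\ge\gamma$.

The labels beginning with $z$ therefore contribute at least
$$4\zeta+3(1-\zeta_0+\zeta_2)\ge3+\zeta+3\zeta_2\ge3+\gamma$$
to the left side of (3). Summing over $z\in X_a$ proves (3). ∎

*Proof of Lemma 3.* For completeness, add $h=0$ to every selected label. The gain is multiplied by $p$ and the loss by at most $p$.

For soundness, consider an intermediate system. Add the coordinate $h$ to all labels of $\mathcal S_0$, including port labels, and let each link act by $(h,y)\mapsto(h,\varphi_e(y))$. A small selection splits, according to $h$, into small selections of $\mathcal S_0$, and both gain and loss add up over $h$. So this system is $4d\delta$-sound.

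Each of its ports $v$ receives at most $8K$ labels. Port $(v,c)$ of $\mathcal S_1$ receives their image under absorption at $c$. By Lemma 1(a), every small selection of $\mathcal S_1$ has
$$\operatorname{loss}\ge(1-\delta)(1-4d\delta)\operatorname{gain}\ge(1-5d\delta)\operatorname{gain}.\qquad∎$$

## C Validity of Splitting

*Proof of Lemma 4.* We use the weights before multiplication by $p^3$.

**Weight and Completeness.** The items replacing $u$ have total weight $4\lambda_u$. The new ports have total weight $3\lambda_u+\sum_ew_e=4\lambda_u-w_u$. Since each old port has at most eight links,
$$\sum_u\lambda_u\le\sum_uw_u+8\sum_vw_v\le8\Omega.$$
So the new total weight is at most $65\Omega$.

Take a selection witnessing $\eta$-completeness, and replace the label $x$ of each split item by the labels representing $x$. Every new port receives one label, and every old port receives the same labels as before. So $\sigma$ is unchanged. The old selection has $\sum_vw_v\le\operatorname{loss}\le\operatorname{gain}=\sum_uw_u$. Hence the gain grows by a factor of at most $4(1+8)=36$.

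**Soundness.** Let $Y$ be a small selection of the new system. We construct a random small selection $X$ of the old one. For an item that was not split, put $X_u=Y_u$.

Fix a split item $u$. Let $\nu_j=\mathbb E_c|Y_{j,c}|$ and $\nu=\nu_1+\nu_2+\nu_3$. Let $\tau$ be the average number of labels received by a grid port of $u$, and let $\tau_e=\mathbb E_c|\Gamma_{e,c}(Y)|$. The nodes replacing $u$ contribute
$$G_u=w_u\nu_1+\lambda_u\nu+\sum_ew_e|Y_e|$$
to $\operatorname{gain}(Y)$, and
$$\sigma_u=w_u\nu_1-\lambda_u(3\tau-\nu)-\sum_ew_e(\tau_e-|Y_e|)$$
to $\sigma(Y)$. Put $\rho=3\tau-\nu+6\delta\nu$.

**Claim 1.** *There is a random set $X_u$ of at most $K$ labels of $u$ such that, for an independent uniform $c\in\mathbb F$,*
$$\nu_1-\rho\le\mathbb E|X_u|\le\nu_1
\qquad\text{and}\qquad
\mathbb E\,|\{x\in X_u:\pi_{3,c}(x)\notin Y_{3,c}\}|\le\rho .$$

*Proof.* Choose a uniform grid port $(c_1,c_2,c_3)$. It receives $I_1\cup I_2\cup I_3$, where $I_j$ is the image of $Y_{j,c_j}$. Two applications of Lemma 1(a) give $\mathbb E|I_j|\ge(1-2\delta)\nu_j$. Hence $\tau\ge\nu_1-2\delta\nu$. Also, the expected number of received labels outside $I_1\cap I_2\cap I_3$ is at most $3\tau-\nu+2\delta\nu$.

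For $\{i,j,k\}=\{1,2,3\}$, define a set $U_k$ of pairs $(h',y_k)$ as the union of two images: that of $Y_{i,c_i}$ under absorbing $y_j$ at $c_j$, and that of $Y_{j,c_j}$ under absorbing $y_i$ at $c_i$. This set has at most $2K$ members and does not depend on $c_k$. Absorbing $y_k$ at $c_k$ maps it onto $I_i\cup I_j$. By Lemma 1(a), the expected number of labels with more than one preimage in $U_k$ is at most $\delta(\nu_i+\nu_j)$.

Call a label $z$ *good* if it lies in $I_1\cap I_2\cap I_3$ and has exactly one preimage in each of $U_1,U_2,U_3$. The expected number of good labels is at least
$$(\nu_1-2\delta\nu)-(3\tau-\nu+2\delta\nu)-2\delta\nu=\nu_1-\rho.\tag{4}$$

For a good $z$, let $y_k$ be the second component of its preimage in $U_k$, and *decode* $z$ to
$$x=\Big(z-\sum_kA_{c_k}y_k,\ y_1,y_2,y_3\Big).$$
Distinct good labels of one port decode to distinct $x$. A preimage of $z$ in $Y_{j,c_j}$ yields a preimage in $U_k$ for both $k\ne j$, so its two blocks are the corresponding $y_k$. Therefore
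$$\pi_{j,c_j}(x)\text{ is the unique preimage of }z\text{ in }Y_{j,c_j},\qquad j=1,2,3.\tag{5}$$

Let $X_u$ consist of all labels decoded at the ports $(c_1,c_2,c)$, as $c$ ranges over $\mathbb F$. This set depends only on $c_1,c_2$. By (5), $\pi_{1,c_1}$ maps it into $Y_{1,c_1}$.

We check that this map is injective. Suppose $x,\tilde x\in X_u$ have the same image, and let $x$ be decoded from $z$ at $(c_1,c_2,c)$. Then $z$ also represents $\tilde x$ at this port. So $\pi_{2,c_2}(\tilde x)$, which lies in $Y_{2,c_2}$, is a preimage of $z$. By (5), it equals $\pi_{2,c_2}(x)$. The maps $\pi_{1,c_1}$ and $\pi_{2,c_2}$ together determine a label, so $x=\tilde x$.

Hence $|X_u|\le|Y_{1,c_1}|\le K$ and $\mathbb E|X_u|\le\nu_1$. By (4) and (5), the expected number of $x\in X_u$ with $\pi_{3,c_3}(x)\in Y_{3,c_3}$ is at least $\nu_1-\rho$. Since $c_3$ is independent of $X_u$, the two remaining inequalities follow. ∎

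**Claim 2.** *For each old link $e=(u,v)$,*
$$\mathbb E\,|\varphi_e(X_u)\setminus\Gamma_v(Y)|\le\tau_e-|Y_e|+\rho+\delta(\nu_1+|Y_e|).$$

*Proof.* Let $U=\psi_e(X_u)\cup Y_e$, so $|U|\le2K$. Absorb $y_3$ at a uniform $c$. Every member of $Y_e$ lands in $\Gamma_{e,c}(Y)$. So does $\psi_e(x)$ whenever $\pi_{3,c}(x)\in Y_{3,c}$, because these two labels have the same image at $(e,c)$. Lemma 1(a) and Claim 1 give
$$(1-\delta)\,\mathbb E|U|\le\tau_e+\rho .$$
If $\psi_e(x)\in Y_e$, the relay sends $\varphi_e(x)$ to $v$. Since $\varphi_e(x)$ is a function of $\psi_e(x)$, we have $|\varphi_e(X_u)\setminus\Gamma_v(Y)|\le|U|-|Y_e|$. The claim now follows from $\mathbb E|U|\le\nu_1+|Y_e|$. ∎

We now compare $X$ with $Y$. Every label of $\Gamma_v(X)\setminus\Gamma_v(Y)$ at an old port $v$ is counted in Claim 2 for some link into $v$. Charge its loss to the split item of that link. The expected gain of $u$ in $X$, less its expected charges, is at least
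$$
\begin{aligned}
&w_u(\nu_1-\rho)-\sum_ew_e\big(\tau_e-|Y_e|+\rho+\delta\nu_1+\delta|Y_e|\big)\\
&\qquad=\sigma_u-6\delta\lambda_u\nu-\delta\sum_ew_e(\nu_1+|Y_e|)\ \ge\ \sigma_u-7\delta G_u .
\end{aligned}
$$
Summing over the split items gives $\mathbb E\,\sigma(X)\ge\sigma(Y)-7\delta\operatorname{gain}(Y)$. Claim 1 also gives $\mathbb E\operatorname{gain}(X)\le\operatorname{gain}(Y)$.

Every outcome $X$ is small, so $\sigma(X)\le\xi\operatorname{gain}(X)$. Therefore $\sigma(Y)\le(\xi+7\delta)\operatorname{gain}(Y)$, which proves the lemma. ∎
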